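\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\def\RR{{\mathbb{R}}}
\def\CC{{\mathbb{C}}}
\def\ZZ{{\mathbb{Z}}}
\numberwithin{equation}{section}
\DeclareMathOperator{\trace}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Question}[Thm]{Question}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}

\title{Null cones and closed orbits \\ of tensors with two large legs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the action of a product of special linear groups on tuples of tensors in which two legs have arbitrary dimensions and the other legs have total dimension $k$. For fixed $k$, we give a deterministic polynomial-time algorithm that computes the dimension of the closed orbit in the orbit closure of a given tensor. In particular, it solves the null cone problem and decides whether the orbit is closed and whether the tensor is stable. For $n\times n\times k$ tensors with $k\le n$, the running time is $(10n/k)^{O(k)}$ times a polynomial in the input length. The algorithm is gradient descent for the Kempf--Ness function of an exponentially large auxiliary tensor, built from the minors of the infinitesimal action. We determine the gap of the moment map for these formats up to a factor $2^{O(k)}n^{O(1)}$. Applications include linear systems of quadrics, the exact weighted $G$-stable rank, and membership in entanglement polytopes. The case of three large legs remains open.
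\end{abstract}

MSC-classifications: 14L24, 68Q25, 90C25

\section{Introduction}
This paper is concerned with exact answers to stability questions for tensors. The group $G=SL_{n_1}(\CC)\times\cdots\times SL_{n_d}(\CC)$ acts on the space $V$ of $n_0$-tuples of tensors in $\CC^{n_1}\otimes\cdots\otimes\CC^{n_d}$. The {\em null cone problem} asks whether $0$ lies in the closure of the orbit of a given $T\in V$. In terms of the moment map $\mu$, a nonzero $T$ satisfies
\begin{equation}\label{eqn:KN}
0\in\overline{G\cdot T}\quad\Longleftrightarrow\quad \inf_{g\in G}\|\mu(g\cdot T)\|>0.
\end{equation}
Scaling algorithms approximate this infimum. They solve the null cone problem once their accuracy is below the smallest positive value of the infimum, which is called the {\em gap}.

For $d=2$, the problem is solved in polynomial time by Garg, Gurvits, Oliveira, and Wigderson~\cite{GGOW} and by Ivanyos, Qiao, and Subrahmanyam~\cite{IQS}. For $d\ge3$, the algorithm of B\"urgisser, Garg, Oliveira, Walter, and Wigderson~\cite{BGOWW} is polynomial in the inverse accuracy, and gives an exponential bound for the null cone problem. B\"urgisser et al.~\cite{BFGOWW19} developed such methods for general actions, bounded the gap by an inverse polynomial for quiver-like actions through total unimodularity, and asked whether the null cone problem is in P. Franks and Reichenbach~\cite{FR} showed that the gap is exponentially small for $n\times n\times n$ tensors. Recently, Criscitiello, Nieuwboer, and Walter~\cite{CNW} found an obstruction to interior-point methods, and Do\u{g}an, Sakabe, and Walter~\cite{DSW} obtained first-order approximation algorithms for several tensor parameters. We know of no earlier deterministic polynomial-time algorithm for the null cone of $n\times n\times 3$ tensors.

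We consider the formats between these two extremes, where $n_1,n_2$ are arbitrary and $k:=n_3+\cdots+n_d$ is a parameter. We also ask for more than null cone membership. The closure of $G\cdot T$ contains exactly one closed orbit, whose dimension we denote by $r(T)$. Our problem is:
\begin{equation}\label{eqn:problem}
\mbox{Given $T\in V$, compute $r(T)$.}
\end{equation}
The tensor $T$ is in the null cone if and only if $r(T)=0$. Its orbit is closed if and only if $r(T)=\dim G\cdot T$, and it is stable if and only if $r(T)=\dim G$. For the complex tensor normal model, these conditions decide the boundedness of the likelihood and the existence and uniqueness of its maximizer~\cite{AKRS,DMW}. The following questions arise:
\begin{itemize}
\item[1.] How does the gap depend on $k$?
\item[2.] The infimum in (\ref{eqn:KN}) is zero for all semistable tensors. Can a descent method nevertheless recognize the closed orbits among them?
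\item[3.] Which other quantities become exactly computable?
\end{itemize}

Our main result (Theorem~\ref{thm:main}) solves (\ref{eqn:problem}) deterministically, in polynomial time for every fixed $k$. For $n\times n\times k$ tensors, the time is quasi-polynomial when $k$ is polylogarithmic in $n$, and is $2^{o(n)}$ when $k=o(n)$, up to a polynomial in the input length. The gap for these formats is $(n/k)^{-k}$ up to a factor $2^{O(k)}n^{O(1)}$ (Theorem~\ref{thm:gap}). We fall short of the general null cone problem: for three large legs, our running time is $2^{O(n)}$. Theorem~\ref{thm:gap} shows that bounded $k$ is the limit for polynomial-time methods that wait for the moment map to fall below the gap at a rate polynomial in the accuracy.

For the null cone alone, the new ingredient is the gap bound, which could equally be inserted into the algorithms of~\cite{BGOWW,BFGOWW19}. For the second question, we tensor a power $T^{\otimes M}$ with the array of $j\times j$ minors of the infinitesimal action at $T$, and test this new tensor for semistability. That such a criterion holds for sufficiently large $M$ is in the spirit of the theorems of Kirwan~\cite{Kirwan} and Reichstein~\cite{Reichstein} on stability in blow-ups. We show that $M$ and the inverse gap of the new tensor are polynomial for fixed $k$, and that its moment map can be evaluated efficiently although it has exponentially many entries. An algebraic approach to closed orbits is found in Derksen and Makam~\cite{DM}.

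Section~\ref{sec:pre} fixes notation and gives a descent algorithm for implicitly represented tensors. Section~\ref{sec:main} proves the gap bounds and the main theorem. Section~\ref{sec:app} treats linear systems of quadrics, the $G$-stable rank, and entanglement polytopes.

\section{Preliminaries}\label{sec:pre}
Let $[n]:=\{1,\ldots,n\}$. Throughout, $d\ge3$, $n_0\ge1$, and $n_1,\ldots,n_d\ge2$. We put
\begin{equation}\label{eqn:parameters}
s:=\sum_{i=1}^dn_i,\qquad k:=\sum_{i=3}^dn_i,\qquad N:=\prod_{i=1}^dn_i,\qquad
D:=\left\lceil\frac{3(d-2)s}{k}\right\rceil^{k},\qquad \Lambda:=dND.
\end{equation}
For fixed $k$, the numbers $D$ and $\Lambda$ are polynomial in $n_1+n_2$. For the format $n\times n\times k$ with $k\le n$, we have $D\le(10n/k)^k$. An input tensor is given by the list of all its entries, which are Gaussian integers in binary. The input length is denoted by $L$.

\subsection{Tensor modules and weights}
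Let $\mathfrak g$ be the Lie algebra of $G$. Let $\mathfrak p\subseteq\mathfrak g$ be the space of tuples of traceless Hermitian matrices, with the Frobenius inner product and norm. Let $\mathfrak t\subseteq\mathfrak p$ consist of the diagonal tuples. We view $\mathfrak t$ as a subspace of $\RR^s=\RR^{n_1}\times\cdots\times\RR^{n_d}$.

A {\em tensor module of order $m$} is an orthogonal direct sum of tensor products, each having at most $m$ factors of the form $\CC^{n_i}$ or $(\CC^{n_i})^*$. Its standard basis is orthonormal. A vector is {\em integral} if its coordinates are Gaussian integers. An element $X\in\mathfrak p$ acts as a Hermitian operator of norm at most $m\|X\|$. In particular, $Y\in\mathfrak t$ multiplies each basis vector by a number $\lambda(Y)$ with $|\lambda(Y)|\le m\|Y\|$. The linear form $\lambda$ is the {\em weight} of that basis vector. For $w\ne0$, define
\[
\nu_w(Y):=\max\{\lambda(Y)\mid \mbox{$\lambda$ is the weight of a basis vector occurring in $w$}\}.
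\]
This is the slope at infinity of $t\mapsto\log\|e^{tY}w\|$. It satisfies $\nu_{w\otimes w'}=\nu_w+\nu_{w'}$.

\begin{Ex}
The space $V$ is a tensor module of order $d$. We identify $\omega\in[n_1]\times\cdots\times[n_d]$ with the $0/1$ vector $(e_{\omega_1},\ldots,e_{\omega_d})\in\RR^s$. Let $\supp T$ be the set of those $\omega$ at which some member of the tuple $T$ has a nonzero entry. Then $\nu_T(Y)=\max_{\omega\in\supp T}\langle\omega,Y\rangle$.
\end{Ex}

\subsection{Stability and the moment map}
A vector $w$ is {\em unstable} if $0\in\overline{G\cdot w}$, and {\em semistable} otherwise. It is {\em stable} if its orbit is closed and its stabilizer is finite. For $w\neq0$, the {\em moment map} $\mu(w)\in\mathfrak p$ is defined by
\[
\langle\mu(w),X\rangle=\langle w,Xw\rangle/\|w\|^2\quad(X\in\mathfrak p).
\]
We have $\|\mu(w)\|\le m$ and $\mu(w\otimes w')=\mu(w)+\mu(w')$. For $T\in V$, the components of $\mu(T)$ are the traceless parts of the one-body marginals of $T/\|T\|$. We use the following classical facts.

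\begin{Thm}[\cite{Birkes,KN,MFK}]\label{thm:classical}
Let $w$ be a nonzero vector of a tensor module.
\begin{itemize}
\item[(1)] $w$ is semistable if and only if some homogeneous invariant polynomial of positive degree is nonzero at $w$. This holds if and only if $\nu_{gw}(Y)\ge0$ for all $g\in G$ and $Y\in\mathfrak t$.
\item[(2)] $\overline{G\cdot w}$ contains a unique closed orbit, and all its other orbits have larger dimension. There are $g\in G$ and $Y\in\mathfrak t$ such that $\lim_{t\to\infty}e^{tY}gw$ exists and lies in the closed orbit.
\item[(3)] $\mu(w)=0$ if and only if $w$ has minimum norm in its orbit. In this case the orbit is closed.
\end{itemize}
\end{Thm}

For $\gamma>0$, we call $w\neq0$ {\em $\gamma$-unstable} if $\nu_{gw}(Y)\le-\gamma\|Y\|$ for some $g\in G$ and nonzero $Y\in\mathfrak t$. The next lemma is the well-known moment-weight inequality.

\begin{Lem}[Weak duality]\label{lem:weak}
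If $w$ is $\gamma$-unstable, then $\|\mu(hw)\|\ge\gamma$ for all $h\in G$.
\end{Lem}
\begin{proof}
Take $g,Y$ as in the definition, and order the coordinates so that the entries of each $Y_i$ are nondecreasing. Write $hg^{-1}=ub$ with $u\in G$ unitary and $b\in G$ upper triangular. The element $b$ does not raise $Y$-weights, on $\CC^{n_i}$ or on its dual. Hence $\langle\mu(bgw),Y\rangle\le\nu_{bgw}(Y)\le\nu_{gw}(Y)\le-\gamma\|Y\|$. The claim follows from $\|\mu(hw)\|=\|\mu(bgw)\|$.
\end{proof}

The following bound adapts an argument of~\cite{BGOWW}.

\begin{Lem}\label{lem:capacity}
If $w$ is a semistable integral vector of a tensor module of order $m$, then $\|gw\|^2\ge s^{-m}$ for all $g\in G$.
\end{Lem}
\begin{proof}
By Theorem~\ref{thm:classical}~(1), an invariant linear functional is nonzero at $w^{\otimes q}$ for some $q\ge1$. The $q$-th tensor power of the module is a direct sum of tensor products with at most $mq$ factors. By the first fundamental theorem for $SL_n$~\cite{Weyl}, the invariant functionals on each summand are spanned by complete contractions made of dual pairings and determinants. So some such contraction $P$, on a single summand, has $P(w^{\otimes q})\ne0$. It has at most $s^{mq}$ nonzero coefficients, all equal to $\pm1$. Since $P(w^{\otimes q})$ is a Gaussian integer,
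\[
1\le|P(w^{\otimes q})|=|P((gw)^{\otimes q})|\le s^{mq/2}\|gw\|^q.\qedhere
\]
\end{proof}

\subsection{Descent for implicit tensors}
Let $h=(h_1,\ldots,h_d)$ be a tuple of matrices with positive determinants. We write $\hat h\in G$ for the tuple with components $(\det h_i)^{-1/n_i}h_i$. The next algorithm is the gradient method of~\cite{BFGOWW19}. We include its analysis because we need a bit complexity that is independent of the dimension of the module.

\begin{Prop}\label{prop:descent}
Let $w\ne0$ be an integral vector of a tensor module of order $m\geq1$. Let $B$ and $1/\gamma$ be given positive integers with $\log\|w\|^2\le B$. Assume the following.
\begin{itemize}
\item[(a)] $w$ is either semistable or $\gamma$-unstable.
\item[(b)] For $h$ with Gaussian rational entries, $\mu(\hat hw)$ has Gaussian rational entries and can be computed in time polynomial in the bit length of $h$ and a parameter $\sigma$.
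\end{itemize}
Then we can decide whether $w$ is semistable in deterministic time polynomial in $\sigma,s,m,B,1/\gamma$.
\end{Prop}
\begin{proof}
Let $\eta:=1/(8m^2)$, $Q:=80m^2s/\gamma$, and $t:=9m^2\gamma^{-2}(B+ms)+1$. Start with $h=I$, and repeat the following step $t$ times.
\begin{quote}
Compute $\mu:=\mu(\hat hw)$. If $\|\mu\|<\gamma$, then answer ``semistable'' and stop. Otherwise round the real and imaginary parts of the entries of $-\eta\mu$ to nearest multiples of $1/Q$, obtaining a Hermitian tuple $E$, and replace $h$ by $(I+E)h$.
\end{quote}
If all $t$ updates are performed, answer ``unstable''.

By Lemma~\ref{lem:weak}, the answer is correct for $\gamma$-unstable $w$. To treat semistable $w$, we estimate the effect of one update. We have
\[
\|E+\eta\mu\|\le s/Q\le\eta\|\mu\|/10,\qquad \eta\|\mu\|\le1/8.
\]
Hence $\|E\|<1/2$, the tuple $I+E$ is positive definite, and
\[
\|\log(I+E)-E\|\le\|E\|^2\le\eta\|\mu\|/5.
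\]
Let $X\in\mathfrak p$ be the traceless part of $\log(I+E)$. Then $\|X+\eta\mu\|\le\eta\|\mu\|/3$, and the update replaces $\hat h$ by $e^X\hat h$. The function $\psi(\tau):=\log\|e^{\tau X}\hat hw\|^2$ has $\psi'(0)=2\langle\mu,X\rangle$. Its second derivative is four times a variance of the operator $X$, so $\psi''\le4m^2\|X\|^2$. Therefore
\[
\psi(1)-\psi(0)\le-\frac43\eta\|\mu\|^2+\frac{32}{9}m^2\eta^2\|\mu\|^2=-\frac89\eta\|\mu\|^2\le-\frac{\gamma^2}{9m^2}.
\]
After $t$ updates we would have $\log\|\hat hw\|^2<-ms$. For semistable $w$ this contradicts Lemma~\ref{lem:capacity}, so the algorithm stops earlier.

Finally, $h$ is a product of at most $t$ tuples with denominator $Q$ and operator norm at most $2$. Its entries therefore have $O(t\log Q)$ bits.
\end{proof}

\section{The gap and the dimension of the closed orbit}\label{sec:main}
We begin with the one place where the format of $V$ matters. Let $A$ be the $0/1$ matrix with $s$ columns whose rows are all $\omega\in[n_1]\times\cdots\times[n_d]$.

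\begin{Lem}\label{lem:subdet}
Every subdeterminant of $A$ has absolute value at most $D$.
\end{Lem}
\begin{proof}
Write a square submatrix as $[A'\mid C]$, where $A'$ consists of columns of the first two legs and $C$ consists of $c\le k$ columns of the other legs. The matrix $A'$ is a submatrix of the incidence matrix of a bipartite multigraph, and so it is totally unimodular. This settles the case $c=0$. For $c\ge1$, the Laplace expansion along $C$ gives
\[
|\det[A'\mid C]|\le\sum_{|R|=c}|\det C_R|,
\]
where $C_R$ is the submatrix on the row set $R$. The sum is at most the product of the column sums of $C$. Now $C$ has at most $s$ rows, and hence at most $x:=(d-2)s$ ones. Since $x\ge k$, the AM--GM inequality bounds the product by
\[
(x/c)^c=(x/k)^c(k/c)^c\le(x/k)^ke^k\le D.\qedhere
\]
\end{proof}

We will use a standard consequence of Cramer's rule:
\begin{itemize}
\item[($*$)] Suppose that a cone in $\RR^s$ is defined by homogeneous equations and inequalities whose integer coefficient matrix has all subdeterminants at most $\Theta\geq 1$ in absolute value. Then each point of the cone is a positive combination of at most $s$ integer vectors $z$ of the cone with $\|z\|_\infty\le\Theta$.
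\end{itemize}
To see this, intersect the cone with an orthant containing the point, compute the extreme rays by Cramer's rule, and apply Carath\'eodory's theorem. Part (2) of the next lemma follows the proximity argument of Cook, Gerards, Schrijver, and Tardos~\cite{CGST}.

\begin{Lem}\label{lem:cone}
Let $S\in V$ be nonzero and $Y\in\mathfrak t$.
\begin{itemize}
\item[(1)] There is $Y'\in\mathfrak t$ with $\|Y'\|\le s^2\Lambda$ such that $\langle\omega,Y'\rangle$ and $\langle\omega,Y\rangle$ have the same sign in $\{-,0,+\}$ for all $\omega\in\supp S$. Moreover, $Y'$ acts with integer eigenvalues on $V$ and on each matrix space $\CC^{n_i}\otimes(\CC^{n_i})^*$.
\item[(2)] If $\nu_S(Y)\ge0$, then there is $Y_0\in\mathfrak t$ with $\nu_S(Y_0)\le0$ and $\|Y-Y_0\|\le s^2\Lambda\,\nu_S(Y)$.
\end{itemize}
\end{Lem}
\begin{proof}
For $z\in\RR^s$, let $u(z):=\sum_i\frac1{n_i}\sum_az_{ia}$. Let $\bar z\in\mathfrak t$ be the orthogonal projection of $z$, obtained by subtracting the mean of each block. Then $\langle\omega,\bar z\rangle=\langle\omega,z\rangle-u(z)$ for all $\omega$. Consider the cone of all $z$ such that $u(z)=0$ and, for every $\omega\in\supp S$,
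\[
\langle\omega,z\rangle\ge0\ \mbox{ if }\langle\omega,Y\rangle\ge0,\qquad
\langle\omega,z\rangle\le0\ \mbox{ if }\langle\omega,Y\rangle\le0.
\]
It contains $Y$. Up to signs and repetitions, its coefficient rows are rows of $A$ and the integer row $Nu$, whose $\ell_1$-norm is $dN$. Expanding along this row and using Lemma~\ref{lem:subdet}, we see that all subdeterminants are at most $\Lambda$ in absolute value. By ($*$), we have $Y=\sum_lc_lz_l$ with at most $s$ terms, where $c_l>0$ and the $z_l$ are integer vectors of the cone with $\|z_l\|_\infty\le\Lambda$. Note that $Y=\sum_lc_l\bar z_l$ and $\|\bar z_l\|\le s\Lambda$.

(1). Take $Y':=\sum_l\bar z_l$. For each $\omega\in\supp S$, the numbers $\langle\omega,z_l\rangle$ are all nonnegative or all nonpositive, so changing the positive coefficients $c_l$ preserves the sign of the sum. The eigenvalues of $\bar z_l$ are the integers $\langle\omega,z_l\rangle$ on $V$, and differences of entries of $z_l$ on the matrix spaces.

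(2). Let $Y_0$ be the sum of those terms $c_l\bar z_l$ for which $\langle\omega,z_l\rangle\le0$ on all of $\supp S$. For any other $l$, some $\omega\in\supp S$ has $\langle\omega,z_l\rangle\ge1$. Then $\langle\omega,Y\rangle>0$, and all terms of $\sum_{l'}c_{l'}\langle\omega,z_{l'}\rangle$ are nonnegative. Hence $c_l\le\langle\omega,Y\rangle\le\nu_S(Y)$, which gives the bound.
\end{proof}

We can now answer the first question. Let $\gamma(V)$ be the infimum of $\|\mu(T)\|$ over all nonzero unstable $T\in V$.

\begin{Thm}\label{thm:gap}
For every format, $\gamma(V)\ge1/(s^2\Lambda)$. For $V=\CC^n\otimes\CC^n\otimes\CC^k$ with $k\ge3$ and $n/k$ an integer at least $2$,
\begin{equation}\label{eqn:gap}
\frac1{27n^5}\left(\frac{10n}{k}\right)^{-k}\le\gamma(V)\le\frac{\sqrt2}{n}\left(\frac nk\right)^{-(k-2)}.
\end{equation}
In particular, along such formats $1/\gamma(V)$ is polynomially bounded in $n$ if and only if $k$ is bounded.
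\end{Thm}
\begin{proof}
If $T$ is unstable, then $\nu_{gT}(Y)<0$ for some $g,Y$. Lemma~\ref{lem:cone}~(1) gives $Y'$ with $\nu_{gT}(Y')\le-1$ and $\|Y'\|\le s^2\Lambda$. Now Lemma~\ref{lem:weak} gives the general bound. The left inequality of (\ref{eqn:gap}) follows from $s\le3n$, $N\le n^3$, and $D\le(10n/k)^k$.

For the right inequality, let $q:=n/k$. Call the three indices of a triple its row, column, and label, and use the labels $0,\ldots,k-1$. We define a set $\Omega$ of triples that is block diagonal in rows and columns. For each $i\in[k-2]$ there is a $q\times q$ block, indexed by $\ZZ/q\ZZ$, which contains
\[
(a,a,i)\ \ (\mbox{all }a),\qquad (0,1,i+1),\qquad (a,a+1,0)\ \ (a\ne0).
\]
The remaining $2q$ diagonal positions carry one triple each. One of these has label $1$, $q-1$ have label $0$, and $q$ have label $k-1$. Two distinct triples of $\Omega$ agree in at most one index. Hence every tensor supported in $\Omega$ has diagonal marginals.

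Consider a weighting $x$ of $\Omega$ with all row and column sums equal to $1$. In block $i$, it has a common value $1-t_i$ on the diagonal and $t_i$ off the diagonal. On the remaining triples it equals $1$. With $f_i:=e_i-e_0\in\RR^k$, its vector of label sums is $(q,\ldots,q)+\delta$, where
\[
\delta=f_1-\sum_{i=1}^{k-2}t_i(qf_i-f_{i+1}).
\]
The linear form with $e_0\mapsto0$ and $e_i\mapsto q^i$ $(i\geq1)$ takes the value $q$ at $\delta$, whatever the $t_i$ are. So no distribution on $\Omega$ has three uniform marginals. By separation, there is $Y\in\mathfrak t$ with $\langle\omega,Y\rangle<0$ on $\Omega$, and all tensors supported in $\Omega$ are unstable.

Now take $t_i:=q^{-i}$. The sum telescopes to $\delta=q^{-(k-2)}f_{k-1}$. The tensor with entries $\sqrt{x_\omega}$ has squared norm $n$, and its moment map has norm $\|\delta\|/n$. This proves (\ref{eqn:gap}). The last assertion follows because $(n/k)^{k-2}$ is at least $n^{(k-2)/2}$ for $k\le\sqrt n$, and at least $2^{\sqrt n-2}$ otherwise.
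\end{proof}

We turn to the second question. Let $\mathfrak m:=\bigoplus_{i=1}^d\CC^{n_i\times n_i}$, on which $G$ acts by conjugation. For $S\in V$, define the linear map
\[
a_S:\mathfrak m\to V,\qquad (X_i)_i\mapsto\bigl(n_iX_i-(\trace X_i)I\bigr)_i\cdot S,
\]
where the dot denotes the action of $\mathfrak g$. Its image is $\mathfrak g\cdot S$, so its rank is $\dim G\cdot S$. The map $S\mapsto a_S$ is linear and equivariant, and preserves integrality.

\begin{Def}\label{def:minor}
For $1\le j\le\dim G$, the {\em minor tensor} $J_j(S)\in(V\otimes\mathfrak m^*)^{\otimes j}$ is the tensor whose coordinate at $((\rho_1,\kappa_1),\ldots,(\rho_j,\kappa_j))$ is the determinant of the matrix $((a_S)_{\rho_p\kappa_{p'}})_{p,p'\in[j]}$.
\end{Def}

The tensor $J_j(S)$ is the antisymmetrization of $a_S^{\otimes j}$, and lies in a tensor module of order $(d+2)j$. It is homogeneous of degree $j$ in $S$, is integral if $S$ is, and satisfies
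\begin{equation}\label{eqn:J}
J_j(gS)=gJ_j(S),\qquad J_j(S)\ne0\ \Longleftrightarrow\ \dim G\cdot S\ge j.
\end{equation}
By the Cauchy--Binet formula,
\begin{equation}\label{eqn:CB}
\|J_j(S)\|^2=(j!)^2\,\mathrm{e}_j(a_S^\dagger a_S),
\end{equation}
where $\mathrm{e}_j$ is the $j$-th elementary symmetric function of the eigenvalues. Define
\[
M:=(d+2)s^4\Lambda,\qquad w_j:=T^{\otimes M}\otimes J_j(T).
\]

\begin{Prop}\label{prop:criterion}
Let $T\in V$ and $1\le j\le\dim G\cdot T$.
\begin{itemize}
\item[(1)] If $r(T)\ge j$, then $w_j$ is semistable.
\item[(2)] If $r(T)<j$, then $w_j$ is $1/(s^2\Lambda)$-unstable.
\end{itemize}
\end{Prop}
\begin{proof}
Write $J:=J_j$. For $g\in G$ and $S:=gT$, we have $\nu_{gw_j}=M\nu_S+\nu_{J(S)}$ by (\ref{eqn:J}).

(1). Let $g\in G$ and $Y\in\mathfrak t$ be arbitrary. Since $r(T)\ge1$, the tensor $T$ is semistable, and $\nu_S(Y)\ge0$. Take $Y_0$ from Lemma~\ref{lem:cone}~(2). Since $\nu_S(Y_0)\le0$, the limit $S':=\lim_{t\to\infty}e^{tY_0}S$ exists. It lies in $\overline{G\cdot T}$, so $\dim G\cdot S'\ge r(T)\ge j$. Thus
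\[
\lim_{t\to\infty}e^{tY_0}J(S)=J(S')\ne0.
\]
Consequently, a basis vector occurring in $J(S)$ has a weight $\lambda$ with $\lambda(Y_0)=0$. Using $j\le s^2$, we get
\[
\nu_{J(S)}(Y)\ge\lambda(Y)=\lambda(Y-Y_0)\ge-(d+2)j\,\|Y-Y_0\|\ge-M\nu_S(Y).
\]
Hence $\nu_{gw_j}(Y)\ge0$, and Theorem~\ref{thm:classical}~(1) applies.

(2). By Theorem~\ref{thm:classical}~(2), we can choose $g$ and $Y$ so that $S_0:=\lim_{t\to\infty}e^{tY}S$ lies in the closed orbit. Then $\nu_S(Y)\le0$, and $S_0$ is the part of $S$ supported on $\{\omega\mid\langle\omega,Y\rangle=0\}$. The vector $Y'$ of Lemma~\ref{lem:cone}~(1) has the same signs on $\supp S$. So $\nu_S(Y')\le0$ and $e^{tY'}S\to S_0$. Since $\dim G\cdot S_0=r(T)<j$,
\[
\lim_{t\to\infty}e^{tY'}J(S)=J(S_0)=0.
\]
Thus all weights occurring in $J(S)\neq0$ are negative on $Y'$, and in particular $Y'\ne0$. These values are integers, because $Y'$ has integer eigenvalues on $V$ and on $\mathfrak m$. Therefore $\nu_{gw_j}(Y')\le-1\le-\|Y'\|/(s^2\Lambda)$.
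\end{proof}

The number $M$ does not enter the instability bound in (2). This is what allows the descent to see a degeneration along which the norm of $T$ stays bounded away from zero.

\begin{Thm}\label{thm:main}
For integral $T\in V$, the number $r(T)$ can be computed in deterministic time $(LD)^{O(1)}$. Within the same time we can decide whether $T$ is in the null cone, whether $G\cdot T$ is closed, and whether $T$ is stable. For fixed $k=n_3+\cdots+n_d$, all these problems are solvable in polynomial time.
\end{Thm}
\begin{proof}
We may assume $T\ne0$. Compute $\dim G\cdot T$ as the rank of $a_T$. By Proposition~\ref{prop:criterion}, $r(T)$ is the largest $j\le\dim G\cdot T$ for which $w_j$ is semistable, and is $0$ if there is no such $j$.

We test each $w_j$ by Proposition~\ref{prop:descent}, with $\gamma=1/(s^2\Lambda)$ and $m=dM+(d+2)j$. Condition (a) is Proposition~\ref{prop:criterion}. Since $d,s,N\le L$, the numbers $m$ and $1/\gamma$ are at most $(LD)^{O(1)}$. By (\ref{eqn:CB}), so is $\log\|w_j\|^2$.

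It remains to check (b). Let $S:=hT$, which has Gaussian rational entries. As $\hat hT$ is a scalar multiple of $S$,
\[
\mu(\hat hw_j)=M\mu(S)+\mu(J_j(S)).
\]
The first term is computed directly. For the second, (\ref{eqn:J}) and (\ref{eqn:CB}) give, for $X\in\mathfrak p$,
\[
2\langle\mu(J_j(S)),X\rangle=\frac{d}{d\tau}\Big|_{\tau=0}\log\mathrm{e}_j\bigl(a_{S+\tau XS}^\dagger\,a_{S+\tau XS}\bigr).
\]
The argument of the logarithm is a polynomial in the real variable $\tau$ of degree at most $2j$. Each of its values is, up to sign, a coefficient of the characteristic polynomial of a matrix of size at most $s^2$. So we obtain the derivative exactly by interpolation. Letting $X$ run over a rational basis of $\mathfrak p$ and solving a linear system, we get $\mu(J_j(S))$ in polynomial time.

Finally, the only fixed point of $G$ in $V$ is $0$, so $T$ is unstable if and only if $r(T)=0$. By Theorem~\ref{thm:classical}~(2), the orbit is closed if and only if $r(T)=\dim G\cdot T$, and $T$ is stable if and only if $r(T)=\dim G$.
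\end{proof}

The unstable tensors in the proof of Theorem~\ref{thm:gap} are easily recognized by linear programming. So that theorem does not rule out a faster algorithm of a different kind.

\begin{Question}
Can the null cone problem for $n\times n\times k$ tensors be solved in time $f(k)L^{O(1)}$ for some function $f$?
\end{Question}

\section{Applications}\label{sec:app}
In this section, $n_0=1$.

\subsection{Linear systems of quadrics and skew forms}
Let $V=\CC^n\otimes\CC^n\otimes\CC^k$. Fix a sign, and let $\theta$ be the involution of $V$ that exchanges the first two legs and multiplies by this sign. The fixed space $V^\theta$ consists of the $k$-tuples of symmetric or of skew-symmetric matrices. The natural group acting on it is $H:=SL_n(\CC)\times SL_k(\CC)$, embedded diagonally in $G$. Linearly independent tuples describe linear systems of quadrics in the symmetric case, and brackets of two-step nilpotent Lie algebras in the skew-symmetric case.

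\begin{Thm}
For integral $T\in V^\theta$, we can decide in deterministic time $(LD)^{O(1)}$ whether $0\in\overline{H\cdot T}$ and whether $H\cdot T$ is closed.
\end{Thm}
\begin{proof}
It suffices to show that both properties are the same for $H$ and for $G$. This is a case of a theorem of Luna~\cite{Luna}, and we give the short argument. Let $T_0$ have minimum norm in $\overline{H\cdot T}$. If $T_0\ne0$, its moment map for $H$ vanishes. The first two marginals of a vector of $V^\theta$ coincide, so its moment map for $G$ vanishes too. By Theorem~\ref{thm:classical}~(3), which also holds for $H$, both $H\cdot T_0$ and $G\cdot T_0$ are closed. This is also true if $T_0=0$. So they are the closed orbits in the respective orbit closures of $T$. The assertion on the null cone follows, and so does the fact that $G\cdot T$ is closed if $H\cdot T$ is.

Conversely, let $G\cdot T$ be closed, so that $T_0\in G\cdot T$. The set $Z:=G\cdot T\cap V^\theta$ is the fixed locus of an involution of a manifold. Its tangent space at $S$ is $(\mathfrak g\cdot S)^\theta$, which by averaging equals the tangent space of $H\cdot S$. So every $H$-orbit in $Z$ is open in $Z$, and hence also closed in $Z$. Thus $T_0\in H\cdot T$, and $H\cdot T$ is closed.
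\end{proof}

\subsection{$G$-stable rank}
Let $\alpha\in\ZZ_{>0}^d$ and $T\ne0$. The $G$-stable rank of Derksen~\cite{Derksen} can be written as
\[
\rk^G_\alpha(T)=\sup_{g\in G}\min_{i\in[d]}\frac{\alpha_i\|gT\|^2}{\|gT\|_{i,\mathrm{op}}^2},
\]
where $\|\cdot\|_{i,\mathrm{op}}$ is the operator norm of the $i$-th flattening. It is approximated by the method of~\cite{DSW}, and we now compute it exactly. We use the following duality, due to Derksen~\cite{Derksen}, in the form given by Hirai~\cite[Section 4.3]{Hirai}:
\begin{equation}\label{eqn:dual}
\frac1{\rk^G_\alpha(T)}=\sup\Bigl\{-\max_{\omega\in\supp uT}\langle\omega,y\rangle\ \Bigm|\ u\in G\mbox{ unitary},\ y\in\RR^s,\ \sum_i\alpha_i\|y_i\|_1\le1\Bigr\}.
\end{equation}
Replacing the positive entries of $y$ by zero does not decrease the objective. As the rank is $G$-invariant, we obtain
\begin{equation}\label{eqn:LP}
\rk^G_\alpha(T)=\min_{g\in G}\ \min\Bigl\{\sum_{i,a}\alpha_ix_{ia}\ \Bigm|\ x\in\RR^s_{\ge0},\ \langle\omega,x\rangle\ge1\ (\omega\in\supp gT)\Bigr\}.
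\end{equation}

\begin{Thm}
For integral $T\neq0$, the number $\rk^G_\alpha(T)$ is rational with denominator at most $D$. It can be computed exactly in deterministic time $(LD\|\alpha\|_\infty)^{O(1)}$.
\end{Thm}
\begin{proof}
Let $\rho:=\rk^G_\alpha(T)$. The linear programs in (\ref{eqn:LP}) have optimal vertices, whose entries have a common denominator at most $D$ by Lemma~\ref{lem:subdet}. This proves the first claim. Also $0<\rho\le\min_i\alpha_in_i$. So it suffices to decide whether $\rho\ge p/q$, for all integers $1\le q\le D$ and $1\le p\le q\min_i\alpha_in_i$.

As in~\cite{Derksen}, we express this as a semistability question. Let $c_i:=q\alpha_in_i-p\ge0$, and let $I_i:=(e_1,\ldots,e_{n_i})\in(\CC^{n_i})^{\oplus n_i}$. Put
\[
w:=T^{\otimes p}\otimes I_1^{\otimes c_1}\otimes\cdots\otimes I_d^{\otimes c_d}.
\]
An invertible matrix has no zero row. Hence, with $m_i(Y):=\max_aY_{ia}$,
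\[
\nu_{gw}(Y)=p\,\nu_{gT}(Y)+\sum_ic_i\,m_i(Y).
\]

Suppose that $\rho\ge p/q$. Given $g$ and $Y$, let $x_{ia}:=m_i(Y)-Y_{ia}\ge0$. Then (\ref{eqn:LP}) gives
\[
\sum_i\alpha_in_im_i(Y)=\sum_{i,a}\alpha_ix_{ia}\ge\frac pq\min_{\omega\in\supp gT}\langle\omega,x\rangle=\frac pq\Bigl(\sum_im_i(Y)-\nu_{gT}(Y)\Bigr).
\]
This says that $\nu_{gw}(Y)\ge0$. So $w$ is semistable.

Suppose that $\rho<p/q$, so that $q\rho-p\le-1/D$. Take an optimal pair $g,x$ in (\ref{eqn:LP}). All entries of $x$ are at most $1$, by optimality. Let $\xi_i$ be the mean of the block $x_i$, and put $Y_{ia}:=\xi_i-x_{ia}$. Then $\|Y\|\le s$, $m_i(Y)\le\xi_i$, and $\nu_{gT}(Y)\le\sum_i\xi_i-1$. Hence
\[
\nu_{gw}(Y)\le-p+q\sum_i\alpha_in_i\xi_i=q\rho-p\le-1/D.
\]
So $w$ is $1/(sD)$-unstable.

The vector $w$ is integral, and its order and the logarithm of its norm are $(LD\|\alpha\|_\infty)^{O(1)}$. We have $\mu(\hat hw)=p\mu(hT)+\sum_ic_i\mu(h_iI_i)$. Thus Proposition~\ref{prop:descent} applies.
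\end{proof}

\subsection{Entanglement polytopes}
For $T\ne0$, the {\em entanglement polytope} $\Delta(T)\subseteq\RR^s$ is the closure of the set of tuples of nonincreasingly ordered spectra of the marginals of $gT/\|gT\|$, for $g\in G$. Let $\mathcal D\subseteq\RR^s$ be the set of tuples of nonincreasing probability vectors. We use two known results.

First, by Franz~\cite{Franz} (see also~\cite{vdB}), $\Delta(T)$ is the intersection of $\mathcal D$ with polytopes $\conv\Omega$, where $\Omega$ runs over a family of subsets of $[n_1]\times\cdots\times[n_d]$. Second, the randomized algorithm of~\cite{BFGOWW18} distinguishes, with bounded error, a rational point of $\Delta(T)$ from a rational point of $\mathcal D$ at $\ell_1$-distance at least $\varepsilon$ from $\Delta(T)$. Its running time is polynomial in the input length and $1/\varepsilon$.

\begin{Thm}
Let $p\in\mathcal D$ have entries in $\ell^{-1}\ZZ$. If $p\notin\Delta(T)$, then its $\ell_1$-distance from $\Delta(T)$ is at least $1/(\ell D)$. Consequently, for integral $T$, membership of $p$ in $\Delta(T)$ is decidable with bounded error in randomized time $(LD\ell)^{O(1)}$.
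\end{Thm}
\begin{proof}
Choose $\Omega$ with $\Delta(T)\subseteq\conv\Omega$ and $p\notin\conv\Omega$. The first block of $p$, and of every $\omega$, sums to $1$. So we can shift a separating functional to obtain $y\in\RR^s$ with $\langle\omega,y\rangle\le0<\langle p,y\rangle$ for all $\omega\in\Omega$. By Lemma~\ref{lem:subdet} and ($*$), some integer vector $z$ with $\|z\|_\infty\le D$ has the same property. Then $\langle p,z\rangle\ge1/\ell$, whereas $\langle p',z\rangle\le0$ for all $p'\in\Delta(T)$. Hence $\|p-p'\|_1\ge1/(\ell D)$. The algorithm of~\cite{BFGOWW18} with $\varepsilon=1/(\ell D)$ now decides membership.
\end{proof}

\end{document}
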